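\documentclass{article}
\usepackage[british]{babel}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[left=3cm,right=2.5cm]{geometry}
\usepackage[round]{natbib}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Prob}[1]{\mathbb{P}\left[#1\right]}
\newcommand{\Expect}[1]{\mathbb{E}\left[#1\right]}
\newcommand{\Reals}{\mathbb{R}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\hD}{\widehat{D}}
\newcommand{\hK}{\widehat{K}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\ball}{ball}

\begin{document}

\title{Brownian couplings, simple connectivity, and shyness}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
A coupling of two reflected Brownian motions is \emph{shy} if, with positive probability, the distance between them stays bounded away from zero. Benjamini, Burdzy and Chen asked whether a simply connected planar domain can support a shy co-adapted coupling. Bramson, Burdzy and Kendall showed that a bounded one cannot if it satisfies uniform exterior sphere and interior cone conditions. Here we prove, with no assumption at all on the boundary, that there is no shy co-adapted coupling (a) in any bounded simply connected planar domain, (b) in any bounded Euclidean domain which is star-shaped, or is CAT(0) with finite intrinsic diameter. Result (a) includes domains in which the Man wins the Lion and Man game, so that the reduction to pursuit and evasion gives no information. The new ingredient is a potential-theoretic inequality which forces the Brownian Man to flee along straight lines.
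\end{abstract}

\section{Introduction}\label{sec:introduction}

Couplings are usually designed to bring two processes together. \citet{BBC} asked when a coupling can instead keep them apart for ever, and called such couplings \emph{shy}. For reflected Brownian motion in an annulus a rotation provides an example. They proved that there is none in a bounded convex planar domain with $C^2$ boundary free of line segments, and asked whether any simply connected planar domain supports one \citep[Open problem 4.5(ii)]{BBC}. \citet{Kendall} treated all bounded convex planar domains, and singled out the simply connected case as the main outstanding problem.

The strongest result on this problem is that of \citet{BBK1}. They excluded shy couplings from bounded domains which are CAT(0) in their intrinsic metric, as simply connected planar domains are, provided that uniform exterior sphere and interior cone conditions hold. Under the same boundary conditions \citet{BBK2} treated a larger class, which includes star-shaped domains. These conditions rule out every non-convex polygon, most Lipschitz domains, and all fractal domains.

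The present paper settles the question for all bounded planar domains. Theorem~\ref{thm:planar} states that \emph{in every bounded simply connected planar domain, every co-adapted coupling of reflected Brownian motions satisfies $\liminf_{t\to\infty}|X_t-Y_t|=0$ almost surely.} Along the way, Theorem~\ref{thm:conical} removes the boundary conditions in every dimension for star-shaped domains, and for CAT(0) domains of finite intrinsic diameter.

We first fix definitions. Let $D\subset\Reals^n$ be a bounded domain. We write $|\cdot|$ for Euclidean norm and for Lebesgue measure; $\ball$, $\dist$ and $\diam$ are Euclidean. There need be no Skorokhod equation in $D$, so we use the standard definition for arbitrary domains, due to \citet{Fukushima}. It agrees with the definition used in the papers above for the domains which they consider \citep{BassHsu}.

\begin{defn}[Reflected Brownian motion]
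\emph{Reflected Brownian motion} in $D$ is the Markov process whose semigroup $(P_t)$ is associated with the Dirichlet form $\frac12\int_D\langle\nabla u,\nabla v\rangle$ on $H^1(D)$.
\end{defn}

The semigroup has a symmetric density $p_t(x,y)$, continuous on $(0,\infty)\times D\times D$. This density has total mass one on $D$, and dominates the density of Brownian motion killed at $\partial D$. By Scheff\'e's lemma $x\mapsto P_t(x,\cdot)$ is continuous in total variation. By Cauchy--Schwarz and $L^2$-contractivity,
\begin{equation}\label{eq:tight}
P_t(x,E)\;\le\;p_2(x,x)^{1/2}\,|E|^{1/2}\qquad(t\ge1).
\end{equation}

\begin{defn}[Co-adapted and shy couplings]
A \emph{co-adapted coupling} is a pair of processes $X$, $Y$, adapted to one filtration $(\FF_t)$ and lying almost surely in $D$ at each fixed time, such that
\[
\Prob{X_{s+t}\in E\mid\FF_s}=P_t(X_s,E),\qquad
\Prob{Y_{s+t}\in E\mid\FF_s}=P_t(Y_s,E)
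\]
for all $s\ge0$, $t>0$ and Borel $E\subseteq D$. It is \emph{shy} if
$\Prob{\liminf_{t\to\infty}|X_t-Y_t|>0}>0$, the limit being taken along rational times.
\end{defn}

The initial law is arbitrary, and the pair $(X,Y)$ need not be Markov. A coupling which is shy in the sense of the papers above is shy in this sense, however the paths are realized at the boundary. Starting points on the boundary, where they make sense, are covered by starting at time $1$.

Let $d(x,y)$ be the infimum of the lengths of paths in $D$ from $x$ to $y$, and let $\hD$ be the completion of $(D,d)$. This space need be neither bounded nor locally compact. The inclusion $D\to\Reals^n$ extends to a $1$-Lipschitz map on $\hD$, through which we interpret $|x-y|$ for $x,y\in\hD$.

The method of \citet{BBK1,BBK2} is to show that a shy coupling would allow a Man to evade a Lion of equal speed, and then that the Lion wins. For general simply connected domains the second assertion is false. Consider the spiral
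\begin{equation}\label{eq:spiral}
D\;=\;\Big\{re^{i\theta}\;:\;\theta>1,\quad 1+\tfrac1{\theta+\pi}<r<1+\tfrac1\theta\Big\}.
\end{equation}
The map $re^{i\theta}\mapsto\big(1+(\theta+\frac{3\pi}2)^{-1}\big)e^{i(\theta+\pi)}$ sends $D$ into itself, is $1$-Lipschitz for $d$, and moves every point through Euclidean distance more than $2$. A Man who stays at the image of the Lion is therefore safe for ever. So any proof of Theorem~\ref{thm:planar} must use more about the two Brownian motions than the equality of their speeds.

The proof runs as follows. A shy coupling gives a set-valued map $F$ on $\hD$, where $F(x)$ is a set of safe positions for the Man when the Lion is at $x$. Equality of speeds makes $F$ non-expansive, and it follows that the iterates of $F$ escape to infinity in $\hD$ at a linear rate. This proves Theorem~\ref{thm:conical}. The additional fact is that the distance from any of the sets $F^k(a)$ obeys the same upper Laplacian bound as the distance from a point in the plane, with constants independent of $k$. This prevents shortest paths to these sets from bending round the boundary. Where $D$ is thin, successive shortest paths must also be nearly parallel. There the Man can only run straight, and so can cover little more than $\diam D$. In Theorem~\ref{thm:planar} we show that this is incompatible with linear escape. Section~\ref{sec:lemmas} contains the lemmas, Section~\ref{sec:theorems} the theorems, and Section~\ref{sec:conclusion} some remaining questions.

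\section{Some lemmas from potential theory and metric geometry}\label{sec:lemmas}

We begin by replacing couplings by sets. Borrowing a term from control theory, call a non-empty relatively closed set $K\subseteq D\times D$ \emph{viable} if, for each $(x,y)\in K$ and each rational $t>0$, some probability measure on $K$ has marginals $P_t(x,\cdot)$ and $P_t(y,\cdot)$. Call $K$ \emph{$\eps$-separated} if $|x-y|\ge\eps$ on $K$. Both properties are preserved by exchanging the two coordinates.

\begin{lem}\label{lem:viable}
If $D$ supports a shy co-adapted coupling, then for some $\eps>0$ there is an $\eps$-separated viable set.
\end{lem}

\begin{proof}
Fix $\eps>0$ and suppose that there is no such set. For bounded lower semicontinuous $v$ on $D\times D$, let $Q_tv(x,y)$ be the infimum of $\int v\,d\mu$ over probability measures $\mu$ with marginals $P_t(x,\cdot)$ and $P_t(y,\cdot)$. Measures on $D\times D$ whose marginals converge form a tight sequence. Hence the infimum is attained and $Q_tv$ is lower semicontinuous. Define lower semicontinuous functions
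\[
v_0=\mathbf 1\{|x-y|<\eps\},\qquad
v_{k+1}=v_k\vee\sup_{t\in\mathbb Q,\,t>0}Q_tv_k,\qquad v=\sup_kv_k .
\]
If $v(x,y)=0$, then for each rational $t>0$ and each $k$ the closed set $\{v_k=0\}$ carries a measure with marginals $P_t(x,\cdot)$ and $P_t(y,\cdot)$. A weak limit point as $k\to\infty$ is carried by $\{v=0\}$. Thus $\{v=0\}$, if non-empty, would be viable and $\eps$-separated. Therefore $v>0$ everywhere, and $v$ has a positive minimum on each compact subset of $D\times D$.

Take any co-adapted coupling and any $T>0$. Let $G$ be the event that $|X_t-Y_t|<\eps$ for some rational $t\ge T$. Then $\Prob{G\mid\FF_s}\ge v_k(X_s,Y_s)$ for all rational $s\ge T$. This is clear for $k=0$, and the inductive step is
\[
\Prob{G\mid\FF_s}\;\ge\;\Expect{v_k(X_{s+t},Y_{s+t})\mid\FF_s}\;\ge\;Q_tv_k(X_s,Y_s).
\]
By L\'evy's zero--one law, almost surely off $G$ we have $v(X_s,Y_s)\to0$ as $s\to\infty$ through the integers. So, for each compact $C\subset D\times D$, Fatou's lemma gives $\Prob{G^c}\le\liminf_s\Prob{(X_s,Y_s)\notin C}$. The laws of $(X_s,Y_s)$ for $s\ge1$ are tight in $D\times D$, by \eqref{eq:tight}. Hence $\Prob{G}=1$. If this holds for all $\eps$ and $T$ then the coupling is not shy.
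\end{proof}

Given a viable set $K$, let $\hK$ be its closure in $\hD\times\hD$, and put
\[
F(x)=\{y\in\hD:(x,y)\in\hK\},\qquad F(A)=\bigcup_{x\in A}F(x).
\]
Write $F^k$ for the $k$th iterate, and $F^{-1}$ for the map obtained by exchanging coordinates. The next lemma expresses equality of speeds. It replaces the Girsanov argument of \citet{BBK1} by a comparison of small-time probabilities, a device used on graphs by \citet[Example 3.5]{BBC}.

\begin{lem}\label{lem:speed}
The sets $F(x)$ are non-empty, and for all $k\ge1$ and $x,x'\in\hD$,
\begin{equation}\label{eq:speed}
d\big(y,F^k(x')\big)\;\le\;d(x,x')\qquad\text{whenever }y\in F^k(x).
\end{equation}
The same holds for $F^{-1}$.
\end{lem}

\begin{proof}
We use two standard estimates of Varadhan type. For $x,x',y\in D$ and $\delta,r>0$,
\begin{align}
\liminf_{t\to0}\,2t\log P_t\big(x,\{z:d(x',z)<\delta\}\big)\;&\ge\;-d(x,x')^2,\label{eq:lower}\\
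\limsup_{t\to0}\,2t\log P_t\big(y,\{z:d(y,z)>r\}\big)\;&\le\;-r^2.\label{eq:upper}
\end{align}
Neither needs boundary regularity. Estimate \eqref{eq:lower} is Schilder's lower bound for the open set of paths which stay in $D$ and end in the given set. For \eqref{eq:upper}, suppose that $E=\{z:d(y,z)>r\}$ is non-empty, and put $u_s=P_s\mathbf 1_E$ and $\psi=d(\cdot,E)\wedge r$. Since $|\nabla\psi|\le1$, the Davies--Gaffney computation gives, for $\theta>0$,
\[
\frac{d}{ds}\int_De^{2\theta\psi}u_s^2
\;=\;-\int_De^{2\theta\psi}\big(|\nabla u_s|^2+2\theta u_s\langle\nabla u_s,\nabla\psi\rangle\big)
\;\le\;\theta^2\int_De^{2\theta\psi}u_s^2 .
\]
Take $t$ small and $\theta=(r-\sqrt t)/t$. For $s\le t$ it follows that the $L^2$ norm of $u_s$ on $\ball(y,\sqrt t)$ is at most $|D|^{1/2}\exp(-(r-\sqrt t)^2/2t)$. The interior mean value inequality for the heat equation bounds $u_t(y)$ by a constant times $t^{-n/4}$ times this quantity. This proves \eqref{eq:upper}.

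Now let $(x,y)\in K$, $x'\in D$ and $r=d(x,x')+\delta$. For small rational $t$ the probability in \eqref{eq:lower} exceeds that in \eqref{eq:upper}. By viability there is $(x_1,y_1)\in K$ with
\[
d(x_1,x')<\delta,\qquad d(y,y_1)\le d(x,x')+\delta .
\]
As $\delta$ is arbitrary, this statement extends by approximation to $(x,y)\in\hK$ and $x'\in\hD$. Apply it repeatedly, with the same $x'$ and with errors $\delta,\delta/2,\delta/4,\ldots$. We obtain $(x_j,y_j)\in K$ such that $x_j\to x'$, while $y_j$ is a Cauchy sequence whose limit is within $d(x,x')+4\delta$ of $y$. The limit lies in $F(x')$. This proves \eqref{eq:speed} for $k=1$, and the general case follows by induction.
\end{proof}

Call $D$ \emph{conical} about $o\in D$ if for each $\lambda\in(0,1)$ there is a map $f_\lambda:\hD\to\hD$ with
\begin{equation}\label{eq:conical}
d(f_\lambda x,f_\lambda y)\le\lambda\,d(x,y),\qquad d(x,f_\lambda x)\le(1-\lambda)\,d(o,x).
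\end{equation}
If $D$ is star-shaped about $o$, then Euclidean dilations have these properties. If $\hD$ is CAT(0), then so does contraction along geodesics from any $o$ \citep[Proposition II.2.2]{BH}.

Every bounded simply connected planar domain is conical, because $\hD$ is CAT(0). This is well known, and we recall the reason. Exhaust $D$ by an increasing sequence of closed Jordan polygons. Each is CAT(0), being built by gluing triangles one at a time along single edges \citep[Theorem II.11.1]{BH}. Their intrinsic metrics decrease to $d$. So $\hD$ is a complete length space satisfying the CAT(0) four-point condition, and is therefore CAT(0) \citep[Proposition II.1.11]{BH}.

Put
\[
S_k(x)\;=\;\sup\{d(o,z):z\in F^k(x)\}.
\]
By \eqref{eq:speed} we have $S_k(x)\le S_k(x')+d(x,x')$. The next lemma is a set-valued form of the escape-rate argument of \citet{KN}; see \citet{GV} for single-valued maps of metric spaces.

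\begin{lem}\label{lem:escape}
If $D$ is conical about $o$, and $K$ is viable and $\eps$-separated, then $S_k(o)\ge k\eps$ for all $k\ge1$, provided that $F(o)$ is bounded in $\hD$.
\end{lem}

\begin{proof}
Note first that $S_k(o)\le kS_1(o)<\infty$. The map $y\mapsto F(f_\lambda y)$ has non-empty closed bounded values and is a strict contraction for Hausdorff distance. By the fixed point theorem of \citet{Nadler} there is $y$ with $y\in F(x)$, where $x=f_\lambda y$. Then $\eps\le d(x,y)\le(1-\lambda)d(o,y)$. Hence, for every $z\in\hD$,
\[
d(z,x)\;\le\;(1-\lambda)d(o,z)+\lambda d(z,y)\;\le\;d(z,y)-\eps+2(1-\lambda)d(o,z).
\]
Starting from $z_0=o$, use \eqref{eq:speed} to choose $z_{j+1}\in F(z_j)$ with $d(z_{j+1},y)\le d(z_j,x)+(1-\lambda)$. Summing over $j<k$,
\[
S_k(o)\;\ge\;d(o,y)-d(z_k,y)\;\ge\;k\eps-(1-\lambda)\,k\,\big(2kS_1(o)+1\big).
\]
Let $\lambda\to1$.
\end{proof}

For the rest of this section $D$ is a bounded simply connected planar domain. We now come to the second-order information carried by a viable set.

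\begin{defn}[Round sets]
Let $R>0$. A non-empty set $A\subseteq\hD$ is \emph{$R$-round} if the function $u_A=(d(\cdot,A)\wedge R)^2$ satisfies $P_tu_A\le u_A+2t$ on $D$ for all rational $t>0$.
\end{defn}

\begin{lem}\label{lem:round}
If $\ball(a,2R)\subseteq D$ then $\{a\}$ is $R$-round. Finite unions of $R$-round sets are $R$-round. If $K$ is viable and $A$ is $R$-round, then $F(A)$ is $R$-round.
\end{lem}

\begin{proof}
The function $u_{\{a\}}(x)=|x-a|^2\wedge R^2$ is a uniform limit of functions $g(|x-a|^2)$, with $g$ smooth and concave, $0\le g'\le1$, and $g$ constant on $[2R^2,\infty)$. These differ from constants by elements of $C_c^\infty(D)$, so they lie in the domain of the generator, and their Laplacians are at most $4$. This gives the first assertion. The second holds because $u_{A\cup B}=u_A\wedge u_B$.

For the third, \eqref{eq:speed} gives $u_{F(A)}(y)\le u_A(x)$ on $K$. So viability implies
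\[
P_tu_{F(A)}(y)\;\le\;P_tu_A(x)\;\le\;u_A(x)+2t\qquad\text{for }(x,y)\in K .
\]
By continuity the outer inequality holds for all $(x,y)\in\hK$ with $y\in D$. Fix $y\in D$. If $a\in A$ and $z\in F(a)$, then Lemma~\ref{lem:speed} gives $d(a,F^{-1}(y))\le d(z,y)$. Hence $\inf\{u_A(x):x\in F^{-1}(y)\}\le u_{F(A)}(y)$, and the result follows.
\end{proof}

We need some elementary facts about $\phi=d(\cdot,A)$, viewed as a function on $D$, for a non-empty set $A\subseteq\hD$. A \emph{descent segment} from $y$, of length $\ell>0$ and unit direction $e$, is a set $\{y+se:0\le s<\ell\}\subset D$ on which $\phi(y+se)=\phi(y)-s$.
\begin{itemize}
\item If $r<\phi(y)\wedge\dist(y,\partial D)$, then the minimum of $\phi$ on the circle of radius $r$ about $y$ is $\phi(y)-r$. So there is a descent segment of length $r$ from $y$. If $\phi$ is differentiable at $y$ then its direction is $e(y)=-\nabla\phi(y)$. In particular $|\nabla\phi|=1$ almost everywhere on $\{\phi>0\}$.
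\item A descent segment cannot be continued by one with a different direction, since cutting the corner would contradict the Lipschitz bound on $\phi$. So each descent segment extends in a straight line until it reaches $\partial D$ or $\{\phi=0\}$. Two descent segments with different initial points can meet only if they are collinear.
\item Let $w$ be a non-initial point of a descent segment with direction $e$. Then $e(z)\to e$ as $z\to w$ through points of differentiability, because any limit of descent segments from such points $z$ is a descent segment from $w$.
\end{itemize}

\begin{lem}\label{lem:sweep}
Let $E$ be a Borel subset, of length $L$, of a line with unit normal $\nu$. Suppose that at each $y\in E$ the function $\phi$ is differentiable, $\langle e(y),\nu\rangle\ge\beta>0$, and there is a descent segment of length $\ell$ from $y$. Then, for $0<v<\ell\beta$, the union of these segments meets the parallel line at height $v$ in a set of length at least $(1-v/(\ell\beta))L$. In particular the union has area at least $\ell\beta L/2$.
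\end{lem}

\begin{proof}
The segments are disjoint, so the sets in question are injective Borel images and are measurable. Let $g_v(y)$ be the abscissa at height $v$ of the segment from $y$. For $y<y'$ the difference $g_v(y')-g_v(y)$ is affine in $v$ and does not vanish on $[0,\ell\beta)$. It is therefore at least $(1-v/(\ell\beta))(y'-y)$. This Lipschitz bound on $g_v^{-1}$ gives the first assertion, and integration in $v$ gives the second.
\end{proof}

Let $A$ be $R$-round. Call $y\in D$ \emph{regular} for $A$ if $0<\phi(y)<R$, if $\phi$ is differentiable at $y$, and if there is a descent segment from $y$ of the full length $\phi(y)$. The next lemma says that shortest paths to a round set almost never meet the boundary on the way.

\begin{lem}\label{lem:straight}
If $A$ is $R$-round, then almost every $y\in D$ with $0<\phi(y)<R$ is regular for $A$.
\end{lem}

\begin{proof}
The function $u_A$ is bounded and has bounded gradient, so it lies in $H^1(D)$. Integrate the inequality $(u_A-P_tu_A)/t\ge-2$ against a non-negative $\zeta\in H^1(D)$ and let $t\to0$. If $\zeta$ vanishes on $\{\phi\ge R\}$, we obtain
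\begin{equation}\label{eq:weak}
\int_D\big(\phi\,\langle\nabla\phi,\nabla\zeta\rangle+2\zeta\big)\;\ge\;0 .
\end{equation}
It is essential that $\zeta$ need not vanish near $\partial D$.

The first step is to \textbf{construct a comb}, assuming that the lemma is false. At points where $\phi$ is positive and differentiable, let $\ell(y)$ be the first $s>0$ with $y+se(y)\in\partial D$. By assumption $\ell(y)<\phi(y)<R$ on a set of positive area. By Fubini's theorem there are then $\eta>0$, a closed segment $\tau\subset D$ of length less than $\eta/4$ with unit normal $\nu$, and a Borel set $E\subseteq\tau$ of positive length on which
\[
\ell(y)>\eta,\qquad \ell(y)+\eta<\phi(y)<R,\qquad \langle e(y),\nu\rangle\ge\tfrac12 .
\]
Put $c=\min_\tau\phi$, so that $\eta<c<R$. The segments $\sigma_y=\{y+se(y):0<s<\ell(y)\}$, $y\in E$, are disjoint, they end on $\partial D$, and $\phi>\eta$ on each of them. For Borel $I\subseteq\tau$ let $\mu(I)$ be the area of $\{\phi<c\}\cap\bigcup_{y\in E\cap I}\sigma_y$. Then $\mu$ is a finite measure without atoms. It is non-zero by Lemma~\ref{lem:sweep}, since $\phi<c$ on these segments at heights between $\eta/4$ and $\eta/2$ above $\tau$.

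Given $N$, cut $\tau$ into $2N+1$ consecutive intervals of equal $\mu$-measure. Choose points $w_0,\ldots,w_N\in E$, in order, in the interiors of the odd-numbered intervals. The comb $\Gamma=\tau\cup\sigma_{w_0}\cup\dots\cup\sigma_{w_N}$ is closed in $D$. For $1\le i\le N$ let $U_i$ be the component of $D\setminus\Gamma$ which contains the points just above the open interval $(w_{i-1},w_i)$. It contains $\sigma_y$ for each $y\in E\cap(w_{i-1},w_i)$, so
\begin{equation}\label{eq:slots}
|U_i\cap\{\phi<c\}|\;\ge\;\mu(\tau)/(2N+1).
\end{equation}

The components $U_i$ are distinct. Indeed, suppose that $U_i=U_j$ with $i<j$. Take points just above the midpoints of the two intervals. Join them both by a segment parallel to $\tau$ and by a path in $U_i$. The resulting loop in $D$ meets the arc $\sigma_{w_0}\cup[w_0,w_i]\cup\sigma_{w_i}$ exactly once, and crosses it there. So its winding numbers about the two ends of this arc differ. But both ends lie on $\partial D$, and both winding numbers vanish because $D$ is simply connected.

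The second step is a \textbf{comparison of areas}, in the manner of the Bishop--Gromov inequality. We claim that for each $U=U_i$,
\begin{equation}\label{eq:areas}
\eta^{-2}\,|U\cap\{\phi<\eta\}|\;\ge\;c^{-2}\,|U\cap\{\phi<c\}| .
\end{equation}
Let $\Sigma$ be the union of the teeth $\sigma_{w_j}$, and put
\[
\chi(s)=\big((s\vee\eta)^{-2}-c^{-2}\big)^+,\qquad
\omega_\delta=1\wedge\frac{\dist(\cdot,\Sigma)}{\delta},\qquad
\zeta=\mathbf 1_U\,\chi(\phi)\,\omega_\delta .
\]
The product $\chi(\phi)\omega_\delta$ vanishes on $\Gamma$, which contains $D\cap\partial U$. So $\zeta$ is bounded and locally Lipschitz on $D$ with bounded gradient, and \eqref{eq:weak} gives
\[
\int_U\big(\phi\chi'(\phi)+2\chi(\phi)\big)\,\omega_\delta
\;+\;\int_U\phi\,\chi(\phi)\,\langle\nabla\phi,\nabla\omega_\delta\rangle\;\ge\;0 .
\]
The second integral tends to zero with $\delta$. To see this, note that $|\nabla\omega_\delta|\le1/\delta$, so the discs of radius $\delta$ about the ends of the teeth contribute $O(\delta)$. Elsewhere $\nabla\omega_\delta$ is zero or perpendicular to the nearest tooth. The tooth from $w$ with direction $e$ therefore contributes at most a constant times
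\[
\int_0^{\ell(w)}\!\!\int_{-1}^1\big|\langle\nabla\phi(w+se+\delta v e^\perp),e^\perp\rangle\big|\,dv\,ds,
\]
where the integrand is taken to be zero when undefined. The integrand is bounded, and it tends to zero pointwise because the tooth is a descent segment. Finally, $s\chi'(s)+2\chi(s)$ equals $2\eta^{-2}-2c^{-2}$ for $s<\eta$, equals $-2c^{-2}$ for $\eta<s<c$, and vanishes for $s>c$. The sets $\{\phi=\eta\}$ and $\{\phi=c\}$ are null, so letting $\delta\to0$ gives \eqref{eq:areas}.

The final step is to \textbf{count components}. Put $\theta=(\eta/c)^2\mu(\tau)>0$. By \eqref{eq:slots} and \eqref{eq:areas}, each $U_i$ meets the open set $\{\phi<\eta\}$ in area at least $\theta/(2N+1)$. Some finite number $q$ of the components of this open set cover all of it except for area at most $\theta/4$, and $q$ does not depend on $N$. Each of these components is disjoint from $\Gamma$, and so meets at most one $U_i$. Hence $(N-q)/(2N+1)\le1/4$, which is false for large $N$.
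\end{proof}

We measure the thickness of $D$ near a point $y\in\hD$ by
\[
m(y)\;=\;\big|\{z\in D:d(y,z)<\Delta\}\big|,\qquad\text{where }\Delta=\diam D+1 .
\]
Say that a path $\pi:[0,1]\to D$ \emph{$\gamma$-follows} the segment $[p,p']$ if there is a continuous non-decreasing surjection $s:[0,1]\to[0,1]$ with $|\pi(u)-p-s(u)(p'-p)|\le\gamma$ for all $u$. The segment itself need not lie in $D$. Our last lemma says that, where $D$ is thin, a slowly receding round set can be followed along an almost straight line.

\begin{lem}\label{lem:run}
Given $\gamma,h\in(0,\frac1{20}]$ and $N\ge1$, there is $\alpha=\alpha(\gamma,h,N)>0$ with the following property. Let $y\in\hD$ have $m(y)<\alpha$. Let $A_0$ be $4h$-round, and let $y_0$ be regular for $A_0$, with descent direction $e$, with $d(y,y_0)<h$ and with $d(y_0,A_0)>2h$. Put $t_0=0$.

Suppose that up to $N$ further $4h$-round sets $A_1,A_2,\ldots$ are presented in turn, where $A_{j+1}$ may depend on the earlier choices and satisfies
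\begin{equation}\label{eq:recede}
d(y_j,A_{j+1})\ge d(y_j,A_j),\qquad d(\cdot,A_{j+1})\le d(\cdot,A_j)+h .
\end{equation}
Then we can respond with points $y_1,y_2,\ldots\in D$ and numbers $t_1,t_2,\ldots$ such that
\begin{enumerate}
\item $d(y_j,A_j)<4h$ and $0\le t_j-t_{j-1}\le4h$;
\item $y_0$ is joined to $y_j$ by a path in $D$ of length at most $t_j+\gamma$ which $\gamma$-follows $[y_0,y_0+t_je]$.
\end{enumerate}
In particular $|y_j-y_0-t_je|\le\gamma$, and so $t_j\le\diam D+\gamma$ and $d(y,A_j)<\Delta$.
\end{lem}

\begin{proof}
Put $\beta=\gamma/(3N^2)$, $\eta=h/(2N)$ and $\alpha=h\beta\eta/4$. Let $\lambda_j=2h-j\eta$, so that $\lambda_j\ge3h/2$ for $j\le N$. We shall arrange that $y_j$ is regular for $A_j$, with descent direction $e_j$ and with $d(y_j,A_j)>\lambda_j$. The point $y_{j+1}$ will be reached from $y_j$, within $D$, by a step shorter than $\beta$ followed by a step $s_je_j$ with $0\le s_j<4h$. We shall also have $|e_{j+1}-e_j|\le2\beta$. Put $t_{j+1}=t_j+s_j$. The resulting path deviates from the ray $\{y_0+te\}$ by at most $N(\beta+2N\beta)\le\gamma$, so both conclusions follow.

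Suppose that this has been done up to stage $j$, and let $\phi=d(\cdot,A_{j+1})$. Consider the full descent segment for $A_j$ from $y_j$. By \eqref{eq:recede}, $\phi>\lambda_j$ at its start, while $\phi<\lambda_{j+1}$ near its end. So it has a compact initial piece, lying in $D$, along which $\phi$ passes from above $\lambda_j$ to below $\lambda_{j+1}$. These properties survive small translations. By Lemma~\ref{lem:straight} and Fubini's theorem, we can translate the piece by less than $\beta\wedge\dist(y_j,\partial D)$ so that almost every point of it with $0<\phi<4h$ is regular for $A_{j+1}$.

Let $E$ be the set of regular points $z$ of the translated piece at which $\lambda_{j+1}<\phi(z)<\lambda_j$ and $\langle e(z),e_j\rangle>0$, where $e(z)=-\nabla\phi(z)$. As $\phi$ is $1$-Lipschitz and descends through an interval of length $\eta$, the set $E$ has length at least $\eta$. From each $z\in E$ there is a descent segment for $A_{j+1}$ of length $h$. All of these lie within intrinsic distance $\diam D+2\gamma+\beta+6h<\Delta$ of $y$.

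Suppose that $|\langle e(z),e_j^\perp\rangle|\ge\beta$ throughout $E$. Then the sign is constant on a subset of length at least $\eta/2$, and Lemma~\ref{lem:sweep} gives $m(y)\ge h\beta\eta/4=\alpha$, contrary to hypothesis. So some $z\in E$ has $|\langle e(z),e_j^\perp\rangle|<\beta$, and hence $|e(z)-e_j|\le2\beta$. Take $y_{j+1}=z$.
\end{proof}

\section{Theorems and proofs}\label{sec:theorems}

The first theorem uses only equality of speeds. It contains the two theorems of \citet{Kendall}, the two main theorems of \citet{BBK1}, and the star-shaped case of \citet{BBK2}.

\begin{thm}\label{thm:conical}
Let $D\subset\Reals^n$ be a bounded domain. Suppose either that $D$ is star-shaped, or that $\hD$ is CAT(0) and has finite diameter. Then $D$ supports no shy co-adapted coupling of reflected Brownian motions.
\end{thm}

\begin{proof}
In both cases $D$ is conical and $\hD$ is bounded. So $S_k(o)$ is bounded in $k$ for every viable set. By Lemma~\ref{lem:escape} no viable set is $\eps$-separated, for any $\eps>0$. Now apply Lemma~\ref{lem:viable}.
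\end{proof}

We turn to the main result.

\begin{thm}\label{thm:planar}
Let $D$ be any bounded simply connected planar domain. Then every co-adapted coupling of reflected Brownian motions in $D$ satisfies
\[
\liminf_{t\to\infty}|X_t-Y_t|\;=\;0\qquad\text{almost surely.}
\]
That is, $D$ supports no shy co-adapted coupling.
\end{thm}

\begin{proof}
Suppose not. By Lemma~\ref{lem:viable} there is an $\eps$-separated viable set. Its map $F$ satisfies
\begin{equation}\label{eq:separated}
d(z,F(a))\;\ge\;\eps-|z-a|\qquad(z,a\in D).
\end{equation}
Fix $o\in D$. Points at mutual distance at least $2\Delta$ have disjoint $\Delta$-neighbourhoods, and $D$ has finite area. Hence, for every $\alpha>0$,
\begin{equation}\label{eq:cover}
\{y\in\hD:m(y)\ge\alpha\}\text{ lies within intrinsic distance $3\Delta$ of a finite subset of $D$.}
\end{equation}

By an \emph{$h$-chain} we mean a finite sequence $a_0,a_1,\ldots$ with $\ball(a_l,8h)\subseteq D$ and $|a_{l+1}-a_l|\le h$. For such a chain, and any $k\ge1$, Lemma~\ref{lem:round} shows that every union of sets $F^k(a_l)$ is $4h$-round. By \eqref{eq:speed}, deleting $F^k(a_l)$ from a union which retains $F^k(a_{l+1})$ increases the distance from that union by at most $h$.

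\medskip
The first step is to show that \textbf{in thin places $F^k(a)$ hardly depends on $a$}. Precisely, for $a,b\in D$ there is $\alpha(a,b)>0$, independent of $k\ge1$, such that
\begin{equation}\label{eq:step1}
y\in F^k(a)\ \text{ and }\ m(y)<\alpha(a,b)\qquad\Longrightarrow\qquad d\big(y,F^k(b)\big)<\Delta .
\end{equation}
Choose $h\le\frac1{20}$ and an $h$-chain $a=a_0,\ldots,a_N=b$. Let $\alpha(a,b)$ be the constant $\alpha(\frac1{20},h,N)$ of Lemma~\ref{lem:run}. Given $k$ and $y$ as in \eqref{eq:step1}, put $B_i=\bigcup_{l=i}^NF^k(a_l)$. Choose $y_0\in D$ with $d(y,y_0)<h$, outside the exceptional null sets of Lemma~\ref{lem:straight} for all the $B_i$. If $d(y_0,B_N)\le2h$ there is nothing to prove. Otherwise, since $d(y_0,B_0)<h$, there is $i$ with $2h<d(y_0,B_i)\le3h$. Apply Lemma~\ref{lem:run} to the sets $A_j=B_{i+j}$, $0\le j\le N-i$. It gives $d(y,B_N)<\Delta$, which proves \eqref{eq:step1}.

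\medskip
The second step is to show that \textbf{$F(o)$ avoids thin places}:
\begin{equation}\label{eq:step2}
\inf\{m(y):y\in F(o)\}\;>\;0 .
\end{equation}
The idea is to let the Lion run beside the Man. By Lemma~\ref{lem:run} a Man in a thin place runs almost straight, and finitely many tracks suffice for the Lion to stay close, in the Euclidean sense, to all such runs. These tracks must be fixed before we decide how thin is thin.

Let $\gamma=(\eps\wedge1)/100$. Let $V\subset\Reals^2$ be a finite set which contains $0$ and comes within $\gamma$ of each point of $\ball(0,\Delta)$. For $z\in D$ put
\[
V(z)=\{v\in V:\text{ some path in $D$ starting at $z$ $2\gamma$-follows }[z,z+v]\}.
\]
Then $0\in V(z)$. There are finitely many possible sets $V(z)$, and $D$ is bounded. So there is a finite set $W\subset D$ such that each $z\in D$ has a \emph{representative} $w\in W$, with $|w-z|\le\gamma$ and $V(w)=V(z)$.

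For each $w\in W$ fix a path in $D$ from $o$ to $w$. For each $v\in V(w)$ fix also a path in $D$ which starts at $w$ and $2\gamma$-follows $[w,w+v]$. Choose $h\le\gamma$ so that all these paths stay at distance more than $8h$ from $\partial D$. Subdividing the paths, we obtain for each pair $(w,v)$ an $h$-chain
\[
o=a_0,\ \ldots,\ a_{l_0}=w,\ \ldots,\ a_M,
\]
whose part up to $a_{l_0}$ depends only on $w$. We also obtain numbers $0=s_{l_0}\le\dots\le s_M=1$ with
\begin{equation}\label{eq:track}
|a_l-w-s_lv|\le2\gamma,\qquad (s_{l+1}-s_l)\,|v|\le\gamma .
\end{equation}
Write $B(i,l)=F(a_i)\cup\dots\cup F(a_l)$. Let $N\ge1$ bound $M$ over these finitely many chains. We claim that $m\ge\alpha(\gamma,h,N)$ on $F(o)$.

Suppose instead that $y\in F(o)$ and $m(y)<\alpha(\gamma,h,N)$. Choose $y_0\in D$ with $d(y,y_0)<h$, outside the exceptional null sets of Lemma~\ref{lem:straight} for all the sets $B(i,l)$ of all the chains. Let $w$ be a representative of $y_0$. This determines $a_0,\ldots,a_{l_0}$. We have $d(y_0,B(0,l_0))<h$, whereas $d(y_0,F(w))\ge\eps-\gamma>4h$ by \eqref{eq:separated}. So there is $i$ with $2h<d(y_0,B(i,l_0))\le3h$. Put $A_0=B(i,l_0)$, and let $e$ be the descent direction for $A_0$ at $y_0$.

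Among the elements of $V(y_0)=V(w)$ within distance $\gamma$ of the ray $\{te:t\ge0\}$, choose $v$ to maximize $\langle v,e\rangle$. Then $\langle v,e\rangle\ge0$. From now on use the chain for $(w,v)$, and put $r_l=s_l\langle v,e\rangle$ for $l_0\le l\le M$. These numbers start from $r_{l_0}=0$ and increase by steps of at most $\gamma$. By \eqref{eq:track},
\begin{equation}\label{eq:beside}
|a_l-y_0-r_le|\;\le\;4\gamma\qquad(l_0\le l\le M).
\end{equation}

We apply Lemma~\ref{lem:run} with $A_j=B(i+j,l_j)$, where $l_{j+1}$ is defined, once $t_j$ is known, to be the largest $l\in[l_0,M]$ with $r_l\le t_j$. Thus $l_j$ is non-decreasing in $j$. Suppose that $A_j$, $y_j$ and $t_j$ have been defined for some $j\le N$. We check that the construction can continue.

The path from $y_0$ to $y_j$ $\gamma$-follows $[y_0,y_0+t_je]$, and $t_j<\Delta$. Choose $v'\in V$ within $\gamma$ of $t_je$. Then $v'\in V(y_0)$, so $v'$ was a competitor in the choice of $v$. Therefore
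\[
t_j\;\le\;\langle v',e\rangle+\gamma\;\le\;r_M+\gamma .
\]
In words, the Man does not outrun the Lion's track. It follows that $r_{l_{j+1}}\ge t_j-\gamma$, whether or not $l_{j+1}=M$. The same bound at the preceding stage gives $r_{l_j}\ge t_j-4h-\gamma$, and for $j=0$ this is trivial. So $|r_l-t_j|\le5\gamma$ whenever $l_j\le l\le l_{j+1}$. For such $l$, \eqref{eq:beside} gives $|a_l-y_j|\le10\gamma$, and then \eqref{eq:separated} gives
\begin{equation}\label{eq:far}
d\big(y_j,F(a_l)\big)\;\ge\;\eps-10\gamma\;>\;4h\;>\;d(y_j,A_j)\qquad(l_j\le l\le l_{j+1}).
\end{equation}
In particular $A_j\ne F(a_{l_j})$, so that
\begin{equation}\label{eq:index}
i+j\;<\;l_j .
\end{equation}
Thus $A_{j+1}=B(i+j+1,l_{j+1})$ is well defined. It is obtained from the union defining $A_j$ by deleting $F(a_{i+j})$, retaining $F(a_{i+j+1})$, and adding only sets covered by \eqref{eq:far}. Hence \eqref{eq:recede} holds.

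The construction therefore continues up to $j=N$. But then \eqref{eq:index} gives $N<l_N\le M\le N$. This contradiction proves \eqref{eq:step2}.

\medskip
The final step is to \textbf{contradict linear escape}. By \eqref{eq:step2} and \eqref{eq:cover}, the set $F(o)$ is bounded in $\hD$. Exchanging coordinates, so is $F^{-1}(o)$. By Lemma~\ref{lem:speed} there is therefore a constant $c$ such that
\begin{equation}\label{eq:depth}
|d(o,x)-d(o,y)|\le c\qquad\text{whenever }y\in F(x).
\end{equation}
Since $D$ is conical, Lemma~\ref{lem:escape} gives
\begin{equation}\label{eq:linear}
k\eps\;\le\;S_k(o)\;\le\;kc\qquad(k\ge1).
\end{equation}
In particular $\hD$ is unbounded.

Fix an integer $q>4\Delta/\eps$, and choose $b\in D$ with $d(o,b)>2qc+\Delta$. By \eqref{eq:depth} the sets $F^q(o)$ and $F^q(b)$ are more than $\Delta$ apart. So \eqref{eq:step1} shows that $m\ge\alpha(o,b)$ on $F^q(o)$. By \eqref{eq:cover}, $F^q(o)$ lies within $3\Delta$ of a finite set $H\subset D$. Consequently, for every $k\ge1$,
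\[
S_{k+q}(o)\;=\;\sup_{x\in F^q(o)}S_k(x)\;\le\;\max_{a\in H}S_k(a)+3\Delta .
\]
Now let $a\in H$ and $y\in F^k(a)$. If $m(y)<\alpha(a,o)$, then $d(o,y)\le S_k(o)+\Delta$ by \eqref{eq:step1}. If not, then \eqref{eq:cover} bounds $d(o,y)$ by a constant independent of $k$ and of $a\in H$. Since $S_k(o)\to\infty$, we conclude that
\[
S_{k+q}(o)\;\le\;S_k(o)+4\Delta\qquad\text{for all large }k .
\]
Hence $\limsup_kS_k(o)/k\le4\Delta/q<\eps$, contradicting \eqref{eq:linear}.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

For bounded planar domains, simple connectivity alone rules out shy co-adapted coupling. Neither hypothesis of Theorem~\ref{thm:planar} can simply be omitted: translation gives a shy coupling in an infinite strip, and rotation gives one in an annulus. The spiral \eqref{eq:spiral} shows that the theorem holds even where the deterministic Man escapes. What defeats the Brownian Man is the boundary condition built into \eqref{eq:weak}, of which the Lion and Man game takes no account.

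Two questions are left open by the method. The first is whether an unbounded simply connected planar domain of finite area can support a shy co-adapted coupling. The proof of Theorem~\ref{thm:planar} uses boundedness to limit the length of straight runs and to choose finitely many tracks, and an infinite straight cusp defeats both uses. The second is whether Theorem~\ref{thm:conical} holds for bounded CAT(0) domains of infinite intrinsic diameter when $n\ge3$. Lemma~\ref{lem:round} extends to all dimensions, with $2t$ replaced by $nt$. However the proof of Lemma~\ref{lem:straight} is planar, and a thin sheet in three dimensions has small volume while still leaving the Man room to turn.

\begin{thebibliography}{99}

\bibitem[Bass and Hsu(1990)]{BassHsu}
R.~F. Bass and P.~Hsu.
The semimartingale structure of reflecting Brownian motion.
\emph{Proc. Amer. Math. Soc.} 108:1007--1010, 1990.

\bibitem[Benjamini, Burdzy and Chen(2007)]{BBC}
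I.~Benjamini, K.~Burdzy and Z.-Q. Chen.
Shy couplings.
\emph{Probab. Theory Related Fields} 137:345--377, 2007.

\bibitem[Bramson, Burdzy and Kendall(2013)]{BBK1}
M.~Bramson, K.~Burdzy and W.~S. Kendall.
Shy couplings, CAT(0) spaces, and the Lion and Man.
\emph{Ann. Probab.} 41:744--784, 2013.

\bibitem[Bramson, Burdzy and Kendall(2014)]{BBK2}
M.~Bramson, K.~Burdzy and W.~S. Kendall.
Rubber bands, pursuit games and shy couplings.
\emph{Proc. London Math. Soc.} 109:121--160, 2014.

\bibitem[Bridson and Haefliger(1999)]{BH}
M.~R. Bridson and A.~Haefliger.
\emph{Metric Spaces of Non-Positive Curvature}.
Springer, Berlin, 1999.

\bibitem[Fukushima(1967)]{Fukushima}
M.~Fukushima.
A construction of reflecting barrier Brownian motions for bounded domains.
\emph{Osaka J. Math.} 4:183--215, 1967.

\bibitem[Gaubert and Vigeral(2012)]{GV}
S.~Gaubert and G.~Vigeral.
A maximin characterisation of the escape rate of non-expansive mappings in metrically convex spaces.
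\emph{Math. Proc. Cambridge Philos. Soc.} 152:341--363, 2012.

\bibitem[Kendall(2009)]{Kendall}
W.~S. Kendall.
Brownian couplings, convexity, and shy-ness.
\emph{Electron. Commun. Probab.} 14:66--80, 2009.

\bibitem[Kohlberg and Neyman(1981)]{KN}
E.~Kohlberg and A.~Neyman.
Asymptotic behavior of nonexpansive mappings in normed linear spaces.
\emph{Israel J. Math.} 38:269--275, 1981.

\bibitem[Nadler(1969)]{Nadler}
S.~B. Nadler, Jr.
Multi-valued contraction mappings.
\emph{Pacific J. Math.} 30:475--488, 1969.

\end{thebibliography}

\end{document}
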